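\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Large data solutions of the 3D Vlasov-Higgs system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Vlasov-Higgs system governs collisionless relativistic particles whose
mass is generated by a self-interacting scalar field. We consider it in three
dimensions, with Yukawa-type couplings and potentials of at most quartic
growth, for smooth data of arbitrary size with bounded momentum support. We
prove that the solution stays smooth unless the mass and the momentum of
particles tend to zero simultaneously. In particular it is global if the
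masses are positive. The exceptional case does occur, and the solution then
continues for all time as a weak solution with Lipschitz field, bounded
momenta and conserved energy.
\end{abstract}

\section{Introduction}
We study the initial value problem for a collisionless relativistic gas whose
particles receive their mass from a scalar field. The unknowns are the field
$\Phi(t,x)\in\R^N$ and the densities $f_\alpha(t,x,p)\ge0$ of finitely many
species, where $x,p\in\R^3$. They satisfy
\begin{gather}
\partial_tf_\alpha+\nabla_pH_\alpha\cdot\nabla_xf_\alpha
-\nabla_xH_\alpha\cdot\nabla_pf_\alpha=0,\qquad
H_\alpha=\sqrt{U_\alpha(\Phi)+|p|^2},\label{vlasov}\\
\partial_t^2\Phi-\Delta\Phi+V'(\Phi)
=-\frac12\sum_\alpha U_\alpha'(\Phi)\int f_\alpha\,\frac{dp}{H_\alpha}.\label{wave}
\end{gather}
Here $U_\alpha$ is the squared mass of a particle, $H_\alpha$ is its energy,
$V$ is the potential of the field, and primes denote derivatives on $\R^N$.
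The system is Lorentz invariant. We assume that $U_\alpha$ and $V$ are smooth
and that
\begin{equation}\label{hyp}
U_\alpha\ge0,\quad V\ge0,\qquad |U_\alpha''|+|U_\alpha'''|\le C,\qquad
|V''(z)|\le C(1+|z|^2).
\end{equation}

The main example is $U_\alpha(z)=g_\alpha^2|z|^2$ with a quartic potential.
This is the collisionless form of the equations for bubble walls in the
electroweak phase transition, see \cite{MP} and \cite[Eq.~(2)]{LVV}. The
choice $U=(M-gz)^2$ gives the scalar sector of the Vlasov equation of nuclear
matter \cite{KLW}. For $U=z^2$ and $V=0$ one obtains collisionless matter in
the Einstein-Fokker theory of gravity \cite{EF}, with metric
$\Phi^2\,\mathrm{diag}(-1,1,1,1)$. The kinetic theory of particles with
variable mass is developed in \cite{CFKT}.

Several related Cauchy problems are understood. For the Vlasov-Maxwell system,
Glassey and Strauss \cite{GS} reduced global regularity to a bound on the
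momenta (see also \cite{BGP,KS}), and a proof of global regularity for large
data has recently been given in \cite{OAI}. For a Klein-Gordon field with the
different, non-covariant coupling $H=\sqrt{1+|p|^2}+\Phi$, weak solutions of
restricted size and a continuation criterion are obtained in
\cite{KRST1,KRST2}. Small solutions of that system and of other Vlasov-wave
systems are studied in \cite{Lee,Big}. The closest result is Calogero's
theorem \cite{Cal} on global classical solutions of the Nordstr\"om-Vlasov
system, which is the case $N=1$, $U=e^{2z}$, $V=0$ with one species. Its proof
uses three properties of that model. The source has a sign, so the mass is
bounded from above. The function $U''$ is small when $U$ is small, which
absorbs a logarithmic singularity. Finally, the mass is bounded from below as
long as the field is bounded, so that a Glassey-Strauss criterion applies.
All three fail for $U=|z|^2$. To our knowledge, the large data problem for
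\eqref{vlasov}--\eqref{hyp} has remained open even for positive masses.

We prescribe $(f_\alpha,\Phi,\partial_t\Phi)_{|t=0}=(f_{\alpha,0},\Phi_0,\Phi_1)$.
The data are called \emph{admissible} if they are smooth and bounded together
with all their derivatives, and if $f_{\alpha,0}\ge0$ vanishes for $|p|$ larger
than some constant. No decay in $x$ is required. The coefficients of
\eqref{vlasov} are singular only where $H_\alpha=0$, so we set
\[
h(t)=\min_\alpha\,\inf\{H_\alpha(t,x,p):(x,p)\in\operatorname{supp}f_\alpha(t)\}.
\]
A solution is called \emph{smooth} if, on compact time intervals, it is bounded
with all its derivatives, its momentum support is bounded, and $h$ has a
positive lower bound.

\begin{Theorem}\label{main}
Assume \eqref{hyp}. Admissible data with $h(0)>0$ launch a unique maximal
smooth solution on an interval $[0,T^*)$. If $T^*<\infty$, then
$h(t)\le C(T^*-t)$. In particular, if the functions $U_\alpha$ are positive,
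then all admissible data launch a unique global smooth solution.
\end{Theorem}

\begin{Theorem}\label{weak}
Assume \eqref{hyp}. For all admissible data there is a solution in the sense of
distributions on $[0,\infty)$ with the following properties. On bounded time
intervals $\Phi$ is bounded and Lipschitz and the momentum support is bounded.
Moreover $0\le f_\alpha\le\|f_{\alpha,0}\|_\infty$, and the energy identity
\eqref{energy} below holds. If $h(0)>0$, this solution coincides on $[0,T^*)$
with the smooth one.
\end{Theorem}

We do not prove uniqueness beyond $T^*$, or when $h(0)=0$.

Theorem \ref{main} allows the mass to vanish, even on open sets, and particles
then move with the speed of light. For example, suppose that the data are
axially symmetric and that each $f_{\alpha,0}$ has compact support disjoint
from $\{x_1p_2-x_2p_1=0\}$. Conservation of angular momentum keeps $|p|$ away
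from zero on bounded time intervals, so $T^*=\infty$ for all couplings
satisfying \eqref{hyp}.

In general the case $T^*<\infty$ cannot be excluded. Take $U=z^2$, $V=0$,
$\Phi_0=1$, $\Phi_1=0$, and $f_0=f_0(p)$ equal to $1$ near $p=0$. Then $f=f_0$,
and $\Phi=\Phi(t)$ solves $\ddot\Phi=-W(\Phi)$, where
\[
W(z)=z\int\frac{f_0\,dp}{\sqrt{z^2+|p|^2}}=W'(0)z+2\pi z^3\log z+O(z^3)
\qquad\text{as }z\downarrow0 .
\]
By concavity $\Phi$ reaches zero in finite time with nonzero speed. Since $W$
is not $C^3$ up to $z=0$, $\Phi$ is not $C^5$ up to that time.

The proofs start from the energy identity
\begin{equation}\label{energy}
\partial_te+\nabla\cdot j=0,
\end{equation}
where, with $\partial=(\partial_t,\nabla)$,
\[
e=\tfrac12|\partial\Phi|^2+V(\Phi)+\sum_\alpha\int H_\alpha f_\alpha\,dp,\qquad
j=-\partial_t\Phi\cdot\nabla\Phi+\sum_\alpha\int pf_\alpha\,dp .
\]
Given a vertex $(t,x)$ we write
\[
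r=|y-x|,\qquad \omega=\frac{y-x}{r},\qquad g^\flat(y)=g(t-r,y),\qquad
\kappa_\alpha=H_\alpha+\omega\cdot p .
\]
The gradient $\nabla g^\flat=(\nabla g-\omega\,\partial_tg)^\flat$ consists of
the derivatives tangent to the past light cone. Integrating \eqref{energy} over
the solid cone gives
\begin{equation}\label{flux}
\int_{r\le t}\Big(\tfrac12|\nabla\Phi^\flat|^2+V(\Phi^\flat)
+\sum_\alpha\int(\kappa_\alpha f_\alpha)^\flat dp\Big)dy=\int_{r\le t}e(0,y)\,dy .
\end{equation}

To bound the momenta we use the scheme of \cite{Cal}: a Glassey-Strauss
representation is arranged so that \eqref{flux} controls all terms but one, and
the last term is handled by a lemma of Pallard \cite{Pa}. Three further
estimates replace the three missing properties. Lemma \ref{field} shows that
the mass is much smaller on average along a trajectory than its pointwise bound
suggests. Lemma \ref{level} shows, by velocity averaging, that the gradient of
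$U'(\Phi)$ carries little flux where the mass is small. Lemma \ref{pair}
controls the linearized flow with no gap between the particle speeds and the
speed of light. Integration along the trajectory of a test particle is a known
way to gain regularity when such a gap is present \cite{KS,JM}. Here we
integrate by parts along both the test particle and the source particle, in an
order determined by which of the two is closer to the light ray joining them.

\section{Preliminaries}
We drop the index $\alpha$. With several species the sources are added, each
one is estimated separately, and the suprema below include all species.

For $0\le\varepsilon\le1$, the \emph{$\varepsilon$-system} is obtained by
replacing $U$ with $U+\varepsilon$. We put
\[
m=\sqrt{U(\Phi)+\varepsilon},\quad c=\tfrac12U'(\Phi),\quad
H=\sqrt{m^2+|p|^2},\quad v=\frac pH,\quad \sigma=\int f\,\frac{dp}H .
\]
The equations become
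\[
\D f=0,\qquad (\partial_t^2-\Delta)\Phi=S:=-V'(\Phi)-c\,\sigma,
\]
where $\D=\partial_t+v\cdot\nabla_x-H^{-1}(c\cdot\nabla\Phi)\cdot\nabla_p$ is
divergence free. Since $U\ge0$ and $U''$ is bounded, we have $|U'|^2\le CU$.
Hence
\begin{equation}\label{cm}
|c|\le Cm,\qquad m\le C(1+|\Phi|).
\end{equation}
A direct computation gives
\begin{equation}\label{char}
\D H=\frac{c\cdot\partial_t\Phi}{H},\qquad
\D v=-\frac{c\cdot\nabla\Phi+v\,(c\cdot\partial_t\Phi)}{H^2}.
\end{equation}

\begin{Lemma}\label{local}
Let the data be admissible and $h(0)\ge\delta>0$. The following statements hold
uniformly in $\varepsilon\in[0,1]$.
\begin{enumerate}
\item[(i)] There is a unique smooth solution on an interval $[0,t_*]$. The time
$t_*$ and the bounds on all derivatives depend only on $\delta$ and the data.
\item[(ii)] Suppose that a smooth solution on $[0,T)$, $T<\infty$, has
$h\ge\delta$, and that its momentum support, $\nabla_{x,p}f$, $\Phi$,
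$\partial\Phi$ and $\partial^2\Phi$ are bounded. Then all derivatives are bounded
in terms of these bounds, $\delta$, $T$ and the data, and the solution extends
beyond $T$.
\item[(iii)] If the solutions with parameters $\varepsilon$ and $0$ both obey
fixed bounds as in (ii), then their difference is $o(1)$ in every $C^k$ norm as
$\varepsilon\to0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
This is the classical energy method, see \cite[Ch.~2]{Maj}. Choose a smooth
function $g$ with $g(s)=\sqrt s$ for $s\ge\delta^2/4$ and
$0\le g'(s)\le1/(2\sqrt s)$. Replace $H$ by $g(m^2+|p|^2)$ and $1/H$ by
$2g'(m^2+|p|^2)$. The new system has smooth coefficients and propagation speed
at most one, and it agrees with the old one while $h\ge\delta/2$.

Let $E_k=\|f\|_{H^k}+\|\Phi\|_{H^{k+1}}+\|\partial_t\Phi\|_{H^k}$, with norms taken
over the sections $|y-x|\le T+1-t$ of a cone, and take the supremum over $x$.
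The force contains one derivative of $\Phi$, and $S$ contains no derivatives.
Thus the Moser product and commutator inequalities give
\[
E_k(t)\le CE_k(0)+C\int_0^t(1+E_k)\,ds,
\]
where $C$ depends only on $k$ and the bounds listed in (ii). Differences of
solutions satisfy the corresponding estimate with $k=0$, with a source
$O(\varepsilon)$ in case (iii). The usual iteration gives (i), Gr\"onwall's
inequality gives (ii), and interpolation gives (iii).
\end{proof}

From now until Section \ref{end} we take $0<\varepsilon\le1$ and consider a
smooth solution of the $\varepsilon$-system on $[0,T)$, $T<\infty$. The notation
$A\lesssim B$ means $A\le CB$, where $C$ depends on $U$, $V$, the data and an
upper bound for $T$, \emph{but not on $\varepsilon$}. Define
\[
P(t)=\max\Big\{16,\ \sup_{s\le t}\ \sup_{\operatorname{supp}f(s)}H\Big\},\qquad
L(t)=\log P(t).
\]
The function $P$ is continuous and non-decreasing. We have $0\le f\lesssim1$ and
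$\sigma\lesssim P^2$. By \eqref{energy}, the integral of $e(t)$ over any ball of
radius $2T+1$ is $\lesssim1$.

Norms and integrals of functions $g^\flat$ are taken over the ball $r\le t$. The
function $\Phi^\flat-\Phi_0$ vanishes on its boundary. So \eqref{flux} and the
inequalities of Sobolev and Hardy give
\begin{equation}\label{cone}
\|\nabla\Phi^\flat\|_2+\|\Phi^\flat\|_6+\|\Phi^\flat/r\|_2
+\int|\Phi^\flat|\frac{dy}{r^2}+\iint(\kappa f)^\flat dp\,dy\lesssim1 .
\end{equation}
For the fourth term we used $\int_0^t|u|\,dr\le\int_0^tr|u'|\,dr$, valid if
$u(t)=0$, and $\|1/r\|_2\lesssim1$. We also have
\begin{equation}\label{kirch}
\Phi(t,x)=\Phi_{\rm hom}(t,x)+\frac1{4\pi}\int S^\flat\,\frac{dy}r,
\end{equation}
where the free wave $\Phi_{\rm hom}$ is bounded with all its derivatives.

The next formula is a version of the representation of \cite{GS}, written in
terms of tangential derivatives as in \cite[Prop.~1]{Cal}. We set
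$\partial_0=\partial_t$ and $\omega_0=1$.

\begin{Proposition}\label{repr}
For a smooth $g(t,x,p)$ with bounded momentum support let
\[
\K g(t,x)=\iint\Big(\frac gH\Big)^\flat dp\,\frac{dy}r .
\]
Then, for $k=0,\dots,3$,
\begin{equation}\label{reprf}
\partial_k\K g=\iint\Big(\frac{\omega_k\D g}{r\kappa}+\mathcal E_kg\Big)^\flat dp\,dy
+\frac1t\int_{r=t}\int\frac{\omega_kg}{\kappa}\Big|_{\rm time\ 0}dp\,dS_y,
\end{equation}
where
\[
|\mathcal E_k|\lesssim\frac1{r^2\kappa}+\frac{m\,|\nabla\Phi^\flat|}{r\kappa^2H}.
\]
\end{Proposition}
\begin{proof}
Write $\K g=\int_0^\infty\iint\delta(t-\tau-r)\,g/(Hr)\,dp\,dy\,d\tau$, and let $\D$
act in the variables $(\tau,y,p)$. Since $\D(t-\tau-r)=-\kappa/H$,
\[
\partial_k\,\delta(t-\tau-r)=-\frac{\omega_kH}{\kappa}\,\D\,\delta(t-\tau-r).
\]
We integrate by parts. A small sphere $r=\rho$ contributes $O(\rho)$, and the
boundary $\tau=0$ gives the last term of \eqref{reprf}. This proves the formula
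with $\mathcal E_k=\D(\omega_k/(r\kappa))$, to which $\omega_k/(Hr^2)$ is added if
$k\ge1$. From $r\kappa=rH+(y-x)\cdot p$ and \eqref{char} we find, on the cone,
\[
\D(r\kappa)=\kappa-\frac{m^2}H-\frac rH\,c\cdot\partial_r\Phi^\flat .
\]
The bound follows from $m^2/(2H)\le\kappa\le2H$, $|\D\omega|\le1/r$ and \eqref{cm}.
\end{proof}

We shall also need some elementary integrals.

\begin{Lemma}\label{calc}
We have
\[
\int_{S^2}\frac{d\omega}{1+\omega\cdot v}\lesssim\log\frac{2H}m,\qquad
\int_{S^2}\frac{d\omega}{(1+\omega\cdot v)^2}=\frac{4\pi H^2}{m^2}.
\]
For fixed $\omega$ and $P\ge m$,
\[
\int_{H\le P}\frac{dp}\kappa\lesssim P^2\log\frac{2P}m,\qquad
\int_{H\le P}\frac{dp}{\kappa^2H}\lesssim\frac{P^2}{m^2}.
\]
\end{Lemma}
\begin{proof}
The first two integrals are computed explicitly, using $1-|v|^2=m^2/H^2$. The
other two follow by integrating first over the direction of $p$.
\end{proof}

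\section{Proof of the main theorems}
\subsection{Bounds on the momenta and on the field}
In this subsection $P=P(t)$ and $L=L(t)$.

\begin{Lemma}\label{field}
On $[0,t]\times\R^3$ we have $|\Phi|\lesssim L^{1/2}$. If $X$ is the trajectory of
a particle and $I\subset[0,t]$ is an interval, then
\begin{equation}\label{avmass}
\int_Im(s,X(s))^2\,ds\lesssim|I|\log L+L^{-3}.
\end{equation}
\end{Lemma}
\begin{proof}
The part of the shell $R\le|p|\le2R$ on which $\kappa\le\beta$ has volume
$\lesssim R^2\beta$. Hence
\[
\int_{R\le|p|\le2R}f\,\frac{dp}H\lesssim R\beta+\frac1{R\beta}\int_{R\le|p|\le2R}\kappa f\,dp .
\]
We optimize in $\beta$ and sum over dyadic $R\ge1$ by the Cauchy-Schwarz
inequality. Let $\sigma_\Lambda$ be the part of $\sigma$ coming from
$|p|\le\Lambda$, where $\Lambda\ge2$. By \eqref{cone} we obtain
\[
\|\sigma_\Lambda^\flat\|_2\lesssim(\log\Lambda)^{1/2}.
\]
By \eqref{cm} and \eqref{cone}, it follows that
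\[
\int\big(|V'(\Phi)|+|c|\sigma_\Lambda\big)^\flat\,\frac{dy}r
\lesssim1+\|\Phi^\flat\|_6^3+\|c^\flat/r\|_2\,\|\sigma_\Lambda^\flat\|_2
\lesssim(\log\Lambda)^{1/2}.
\]
Taking $\Lambda=P$ in \eqref{kirch} proves the first claim.

Now take $\Lambda=L^{20}$. Then $m(s,X(s))\lesssim(\log L)^{1/2}+J(s)$, where
\[
J(s)=\int\big(|c|(\sigma-\sigma_\Lambda)\big)^\flat\,\frac{dy}r\lesssim L^{1/2}
\]
and the vertex is $(s,X(s))$. It suffices to show that
$\int_0^tJ\,ds\lesssim L^{-4}$. Put $a=1+\omega\cdot\dot X(s)$ and $\eta=L^{-10}$.
On the set where $r\le\eta$ or $a\le\eta$, the $L^2$ norm of $1/r$ is
$\lesssim\eta^{1/2}$. This set contributes
$\lesssim\|c\|_\infty\|\sigma^\flat\|_2\,\eta^{1/2}\lesssim L^{-4}$ to $J$. On its
complement we have $1/r\le a/\eta^2$. For fixed $y$ we substitute
$\tau=s-|y-X(s)|$, so that $d\tau=a\,ds$. Since
$\sigma-\sigma_\Lambda\le\Lambda^{-2}e$, the complement contributes
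$\lesssim L^{1/2}\eta^{-2}\Lambda^{-2}\le L^{-4}$ to $\int_0^tJ\,ds$.
\end{proof}

We next use the averaging lemma of DiPerna and Lions \cite{DL} in the following
form. Suppose that $G,G_0,G_1\in L^2(\R^4\times\R^3_v)$ vanish for $|v|\ge1$ and
that $(\partial_t+v\cdot\nabla_x)G=G_0+\nabla_v\cdot G_1$. Then
\begin{equation}\label{aver}
\Big\|\int G\,dv\Big\|_{H^{1/4}(\R^4)}\le C\big(\|G\|_2+\|G_0\|_2+\|G_1\|_2\big).
\end{equation}
We fix a smooth function $0\le\chi\le1$ with $\chi=0$ on $(-\infty,1]$ and
$\chi=1$ on $[2,\infty)$.

\begin{Lemma}\label{split}
There is an absolute constant $k\ge1$ with the following property. For every
vertex $(t,x)$ and every $0<\mu\le1$ there is $S_1\in C^\infty(\R^4)$ such that
\[
\|S_1\|_{C^2}\lesssim(P/\mu)^k,\qquad
\|S-S_1\|_{L^2((0,t)\times B(x,t))}\lesssim P^k\mu^{1/2}.
\]
\end{Lemma}
\begin{proof}
The exponent $k$ may increase from line to line. Choose a cutoff $\zeta$ with
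compact support in $(0,t)\times B(x,t+1)$, equal to one on
$[\mu,t-\mu]\times B(x,t)$, and with $|\partial\zeta|\lesssim1/\mu$. If $t\le2\mu$,
take $\zeta=0$. Let
\[
S_0=-\zeta V'(\Phi)-\zeta\chi(m/\mu)\,c\,\sigma .
\]
Both terms of $S$ are $\lesssim P^3$, and $|c|\lesssim\mu$ where $m\le2\mu$. So
$S-S_0$ obeys the required $L^2$ bound. We claim that
\begin{equation}\label{S0}
\|S_0\|_{H^{1/4}(\R^4)}\lesssim(P/\mu)^k .
\end{equation}
By the energy bound, $\zeta V'(\Phi)$ obeys this estimate even in $H^1$. For the
other term we use $v$ in place of $p$ as a variable. Then
$dp/H=m^2(1-|v|^2)^{-2}dv$. By \eqref{char}, the function $\tilde f(t,x,v)=f(t,x,p)$
solves $(\partial_t+v\cdot\nabla_x+\Gamma\cdot\nabla_v)\tilde f=0$ with
\[
\Gamma=-\frac{1-|v|^2}{m^2}\big(c\cdot\nabla\Phi+v\,(c\cdot\partial_t\Phi)\big).
\]
Put $\gamma=\zeta\chi(m/\mu)\,c\,m^2(1-|v|^2)^{-2}$ and $G=\gamma\tilde f$. Then
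$\int G\,dv=\zeta\chi(m/\mu)c\,\sigma$, and componentwise
\[
(\partial_t+v\cdot\nabla_x)G
=\tilde f\,\big[(\partial_t+v\cdot\nabla_x)\gamma+\nabla_v\cdot(\gamma\Gamma)\big]
-\nabla_v\cdot(\Gamma G).
\]
On the support of these terms, $\mu\le m\le P$ and $1-|v|^2\ge\mu^2/P^2$. Hence
$G$, $\Gamma G$ and the first term on the right are
$\lesssim(P/\mu)^k(1+|\partial\Phi|)$. The energy bound and \eqref{aver} give
\eqref{S0}.

Let $S_1$ be the mollification of $S_0$ at scale $\ell$. Then
$\|S_1\|_{C^2}\lesssim P^3\ell^{-2}$ and
$\|S_0-S_1\|_2\lesssim\ell^{1/4}(P/\mu)^k$. We take for $\ell$ a large power of
$\mu/P$.
\end{proof}

\begin{Lemma}\label{level}
For every vertex $(t,x)$,
\[
\big\|\,|\nabla c^\flat|\,\log_+(1/|c^\flat|)\,\big\|_2\lesssim L .
\]
\end{Lemma}
\begin{proof}
Let $\Psi$ solve $(\partial_t^2-\Delta)\Psi=S_1$ with data $(\Phi_0,\Phi_1)$. Its
derivatives of order at most two are $\lesssim(P/\mu)^k$. The energy inequality
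for $\Phi-\Psi$ on the solid cone gives
\begin{equation}\label{diff}
\|\nabla\Phi^\flat-\nabla\Psi^\flat\|_2\lesssim P^k\mu^{1/2}.
\end{equation}
Let $u=\frac12\partial_iU(\Phi^\flat)$ be a component of $c^\flat$. For $0<\nu\le1$ put
\[
u_\nu=\max\{-\nu,\min\{u,\nu\}\},\qquad
W=\frac12\sum_l\partial_i\partial_lU(\Phi^\flat)\,\nabla\Psi_l^\flat .
\]
By \eqref{hyp} and \eqref{diff}, $\|\nabla u-W\|_2\lesssim P^k\mu^{1/2}$. Moreover
\[
|W|\lesssim(P/\mu)^k,\qquad
|\nabla\cdot W|\lesssim(P/\mu)^k\big(|\nabla\Phi^\flat|+1/r\big).
\]
Integrating by parts in the last integral below, we obtain
\[
\int_{|u|\le\nu}|\nabla u|^2dy
=\int\nabla u_\nu\cdot(\nabla u-W)\,dy+\int\nabla u_\nu\cdot W\,dy
\lesssim P^k\mu^{1/2}+\nu(P/\mu)^k .
\]
We choose $\mu=\nu^{1/(2k)}$ and sum over the components. With \eqref{cone} this
gives
\[
\|\nabla c^\flat\|_{L^2(|c^\flat|\le\nu)}\lesssim\min\{1,P^k\nu^{1/(8k)}\}.
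\]
Since $\log_+(1/|c|)=\int_0^1\mathbf 1_{|c|\le\nu}\,d\nu/\nu$, the lemma follows from
Minkowski's inequality.
\end{proof}

\begin{Proposition}\label{point}
For every vertex $(t,x)$,
\[
|\partial\Phi(t,x)|\lesssim P^2L+P^2\int|\partial\Phi|^\flat\,\frac{dy}r .
\]
\end{Proposition}
\begin{proof}
We differentiate \eqref{kirch}. The term $V'(\Phi)$ contributes
$\lesssim1+P^2\int|\partial\Phi|^\flat dy/r$, because $|V''(\Phi)|\lesssim L$. To the
matter term we apply Proposition \ref{repr} with $g=cf$. Here $\D g=f\,\D c$, and
on the cone
\[
\D c=\frac\kappa H\,\partial_tc+v\cdot\nabla c^\flat .
\]
The boundary term is bounded by \eqref{cm} and Lemma \ref{calc}. Since
$f\lesssim1$, it remains to estimate four integrals over $\{r\le t,\ H\le P\}$, in
which all functions are evaluated on the cone:
\begin{align*}
\mathcal Z_0&=\iint\frac{|\partial\Phi|}{rH}\,dp\,dy,&
\mathcal Z_1&=\iint\frac{|\nabla c^\flat|}{r\kappa}\,dp\,dy,\\
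\mathcal Z_2&=\iint\frac{m}{r^2\kappa}\,dp\,dy,&
\mathcal Z_3&=\iint\frac{m^2|\nabla\Phi^\flat|}{r\kappa^2H}\,dp\,dy .
\end{align*}
Clearly $\mathcal Z_0\lesssim P^2\int|\partial\Phi|^\flat dy/r$. For the others we use
Lemma \ref{calc} and \eqref{cone}.

\noindent\textit{Estimate for $\mathcal Z_1$.} By \eqref{cm},
$\log(2P/m)\lesssim L+\log_+(1/|c|)$. The Cauchy-Schwarz inequality and Lemma
\ref{level} give $\mathcal Z_1\lesssim P^2L\,\|1/r\|_2\lesssim P^2L$.

\noindent\textit{Estimate for $\mathcal Z_2$.} Since
$m\log(2P/m)\lesssim(1+|\Phi|)L$, we have $\mathcal Z_2\lesssim P^2L$.

\noindent\textit{Estimate for $\mathcal Z_3$.} We have
$\mathcal Z_3\lesssim P^2\|\nabla\Phi^\flat\|_2\|1/r\|_2\lesssim P^2$.
\end{proof}

The following lemma is due to Pallard \cite{Pa}. The weighted $L^2$ form is the
one used in \cite{Cal}.

\begin{Lemma}\label{pallard}
Let $X$ be the trajectory of a particle in the support of $f$, let
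$m_X(s)=m(s,X(s))$, and let $I\subset[0,t]$ be an interval. Then, with vertex
$(s,X(s))$ in the inner integral,
\[
\int_Im_X(s)\int|\partial\Phi|^\flat\,\frac{dy}r\,ds
\lesssim\Big(\int_Im_X^2\log\frac{2P}{m_X}\,ds\Big)^{1/2}.
\]
\end{Lemma}
\begin{proof}
The left side equals
\[
\int_0^t\int_{I\cap(\tau,t]}\int_{S^2}m_X(s)\,(s-\tau)\,
|\partial\Phi|\big(\tau,X(s)+(s-\tau)\omega\big)\,d\omega\,ds\,d\tau .
\]
For fixed $\tau$ the map $(s,\omega)\mapsto X(s)+(s-\tau)\omega$ is injective, since
$|\dot X|<1$. Its Jacobian is $(s-\tau)^2(1+\omega\cdot\dot X)$. We apply the
Cauchy-Schwarz inequality in $(s,\omega)$, the energy bound and Lemma \ref{calc}.
\end{proof}

\begin{Proposition}\label{bounds}
On $[0,T)$ we have $P+|\Phi|+|\partial\Phi|+|\D H|\lesssim1$.
\end{Proposition}
\begin{proof}
Suppose that $P$ reaches the value $2^n>2P(0)$, and let $t_n$ be the first time at
which it does. Put $I=[t_{n-1},t_n]$, $P=2^n$ and $L=n\log2$. There is a particle
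in the support of $f$ for which $H^2$ increases by at least $P^2/2$ within $I$. By
\eqref{cm} and \eqref{char}, $|\D H^2|\lesssim m|\partial\Phi|$. Proposition
\ref{point} and Lemma \ref{pallard} therefore give
\[
1\lesssim L\int_Im_X\,ds+\Big(\int_Im_X^2\log\frac{2P}{m_X}\,ds\Big)^{1/2}
\lesssim\theta+\theta^{1/2},
\]
where $\theta=L\int_I(1+m_X^2)\,ds$. Hence $\theta\gtrsim1$. On the other hand
$\theta\lesssim|I|L\log L+L^{-2}$ by \eqref{avmass}. For $n$ larger than a constant,
we conclude that
\[
t_n-t_{n-1}\gtrsim\frac1{n\log n}.
\]
The series on the right diverges, while $t_n<T$. Thus $n\lesssim1$, which means
$P\lesssim1$. Lemma \ref{field} now bounds $\Phi$. Proposition \ref{point} and
Gr\"onwall's inequality bound $\partial\Phi$, and \eqref{char} bounds $\D H$.
\end{proof}

\subsection{Bounds on the derivatives}
In this subsection we assume that $h\ge\delta_0>0$ on $[0,T)$. Constants may depend
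on $\delta_0$, but still not on $\varepsilon$. On the support of $f$ the energy $H$
is now comparable to one, while $m$ may be arbitrarily small. Let
\[
M(t)=16+\sup_{s\le t}\|\nabla_{x,p}f(s)\|_\infty .
\]
By the Vlasov equation, $|\partial_tf|\lesssim M$ as well.

\begin{Lemma}\label{second}
We have $\|\partial^2\Phi(t)\|_\infty\lesssim M(t)$. Moreover, let $\zeta=\zeta(\tau)$
be a fixed smooth function vanishing near $\tau=0$, and let $0<\eta\le1$. Then
\begin{equation}\label{near}
\Big|\nabla_x^2\int\big(1-\chi(r/\eta)\big)(\zeta S)^\flat\,\frac{dy}r\Big|
\lesssim M(t)\,\eta^{1/2}.
\end{equation}
\end{Lemma}
\begin{proof}
For a spatial derivative $\partial_j$ we write
\[
-\partial_jS=G_j+\int g\,\frac{dp}H,\qquad
G_j=\partial_jV'(\Phi)+\int f\,\partial_j\Big(\frac cH\Big)dp,\qquad g=c\,\partial_jf .
\]
Since $|\partial G_j|\lesssim M+|\partial^2\Phi|$, the retarded integral of $G_j$ can be
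differentiated directly. To $g$ we apply Proposition \ref{repr}. We have
$|g|\lesssim mM$, and differentiating the Vlasov equation gives
\[
\D g=(\D c)\,\partial_jf+c\,H^{-1}(c\cdot\nabla\partial_j\Phi)\cdot\nabla_pf+O(mM).
\]
Apart from the middle term, all contributions to \eqref{reprf} are
$\lesssim M(1+\sum_i\mathcal Z_i)\lesssim M$. In the middle term we integrate by parts
in $p$. As $|\nabla_p(H\kappa)^{-1}|\lesssim\kappa^{-2}$, Lemma \ref{calc} bounds its
contribution by a constant times
\[
\iint\Big(\frac{m^2f}{\kappa^2}\,|\partial^2\Phi|\Big)^\flat dp\,\frac{dy}r
\lesssim\int|\partial^2\Phi|^\flat\,\frac{dy}r .
\]
We recover $\partial_t^2\Phi$ from the wave equation and obtain
\[
\|\partial^2\Phi(t)\|_\infty\lesssim M(t)+\int_0^t\|\partial^2\Phi(s)\|_\infty\,ds .
\]
This proves the first claim.

For \eqref{near}, fix $t$ and multiply $G_j$ and $g$ by
$\zeta(\tau)\big(1-\chi((t-\tau)/\eta)\big)$. The derivative of this factor is
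$O(1/r)$ on the cone, which gives one more term of type $\mathcal Z_2$. All
integrals are now restricted to $r\le2\eta$, where $\|1/r\|_2\lesssim\eta^{1/2}$ and
$\int r^{-2}dy\lesssim\eta$. Since $\Phi$ is bounded, the same estimates give
\eqref{near}.
\end{proof}

Inserted directly into the linearized characteristic equations, this bound would
give only a Riccati inequality for $M$. The next lemma replaces $M$ by its
logarithm.

\begin{Lemma}\label{pair}
Let $0\le t_0\le t\le t_1<T$ and $\LL=\log M(t_1)$. Let $X$ be the trajectory of a
particle in the support of $f$, and put $c_X(s)=c(s,X(s))$. Then, for every scalar
$w\in C^1([t_0,t])$ and $1\le i,j\le3$,
\[
\Big|\int_{t_0}^tw\,c_X\cdot\partial_i\partial_j\Phi(s,X(s))\,ds\Big|
\lesssim\LL\,|w(t_0)|+\int_{t_0}^t\big(\LL\,|\dot w|+\LL^2|w|\big)\,ds .
\]
\end{Lemma}
\begin{proof}
Cutting off $w$ at the endpoints increases $\int|\dot w|$, in the limit, by at most
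$|w(t_0)|+|w(t)|$. So we may assume that $w$ has compact support in $(t_0,t)$. We
put $M=M(t_1)$, $\eta=M^{-2}$ and $\psi=wc_X$.

\smallskip
\noindent\textit{Step 1: a one-dimensional inequality.} Let $z$ be a function on an
interval of length at most $T$ with $|z'|\lesssim1$ and $|z''|\lesssim M$. Truncating
each component at height $\nu$ and integrating by parts, as in Lemma \ref{level},
gives $\int_{|z|\le\nu}|z'|^2\lesssim\nu M$. Hence
\[
\int|z'|\log_+\frac1{M|z|}\lesssim\int_0^{1/M}(\nu M)^{1/2}\,\frac{d\nu}\nu\lesssim1 .
\]
For bounded $\varphi\ge0$ it follows that
\begin{equation}\label{oned}
\int\varphi\,|z'|\log\Big(2+\frac1{|z|}\Big)\lesssim\LL\int\varphi+\sup\varphi .
\end{equation}
By Lemma \ref{second}, this applies to $z=c_X$ and to the restriction of $c$ to any
light ray.

\smallskip
\noindent\textit{Step 2: reduction to pairs of trajectories.} Let $\zeta(\tau)$ vanish
near $0$ and equal $1$ for $\tau\ge t_*$, with $t_*$ from Lemma \ref{local}. The free
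wave and the source $(1-\zeta)S$ give bounded contributions to $\nabla^2\Phi$. So does
the part of \eqref{kirch} estimated in \eqref{near}. We are left with the integral of
$\chi(r/\eta)(\zeta S)^\flat/r$.

The flow preserves volume. Therefore, up to a constant factor, the matter part of
this integral at the point $(s,x)$ is
\[
\iint\Big[\int q(\tau)\,\chi\Big(\frac{s-\tau}\eta\Big)\,\delta(Q)\,d\tau\Big]
f_0(x_0,p_0)\,dx_0\,dp_0 .
\]
Here $Y(\tau)$ is the trajectory issued from $(x_0,p_0)$, $q$ is the value of
$\zeta c/H$ along it, and
\[
Q=\tfrac12\big((s-\tau)^2-|R|^2\big),\qquad R=x-Y(\tau).
\]
The trajectories $X$ and $Y$ may belong to different species. After differentiating
twice and setting $x=X(s)$, we have to estimate
\begin{equation}\label{pairint}
\mathcal I_Y=\iint\psi(s)\cdot q(\tau)\,\chi\,
\big(R_iR_j\,\delta''(Q)-\delta_{ij}\,\delta'(Q)\big)\,d\tau\,ds .
\end{equation}

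Let $u=\dot X(s)$ and $v=\dot Y(\tau)$, and let $m_X$ and $m$ be the masses of the two
particles. Put
\[
A=\partial_sQ=s-\tau-R\cdot u,\qquad B=-\partial_\tau Q=s-\tau-R\cdot v,\qquad
\Sigma=A+B .
\]
On $\{Q=0\}$ we have $s-\tau=r$ and $R=-r\omega$, so that
\[
A=ra,\quad B=rb,\qquad a=1+\omega\cdot u,\quad b=1+\omega\cdot v .
\]
As $\varepsilon>0$ and $r\ge\eta$, both $A$ and $B$ have positive lower bounds there.
This justifies the operations with $\delta(Q)$; the size of these lower bounds will
not be used. We compute
\begin{align*}
\partial_sA&=1-|u|^2-R\cdot\dot u,&\partial_sB&=-\partial_\tau A=1-u\cdot v,\\
\partial_\tau B&=-(1-|v|^2)-R\cdot\dot v,&
\partial_s\partial_\tau\Sigma&=v\cdot\dot u-u\cdot\dot v .
\end{align*}
From $2a=|u+\omega|^2+1-|u|^2$ and the same identity for $b$ we get
\[
1-|u|^2\le2a,\qquad1-|v|^2\le2b,\qquad|v+\omega|^2\le2b,\qquad1-u\cdot v\le2(a+b).
\]
By \eqref{char}, $|\dot u|\lesssim m_X$ and $|\dot v|\lesssim m$. Define
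\[
\lambda_X=\frac1r+\frac{m_X}a,\qquad\lambda=\frac1r+\frac mb .
\]
Then, on $\{Q=0\}$,
\begin{equation}\label{symb}
\frac{|\partial_sA|}A+\frac{|\partial_s\Sigma|}\Sigma\lesssim\lambda_X,\qquad
\frac{|\partial_\tau B|}B+\frac{|\partial_\tau\Sigma|}\Sigma\lesssim\lambda,\qquad
\frac{|\partial_s\partial_\tau\Sigma|}\Sigma\lesssim\lambda_X\lambda .
\end{equation}

\smallskip
\noindent\textit{Step 3: two integrations by parts.} We use the identities
\[
\delta''(Q)=\frac1\Sigma(\partial_s-\partial_\tau)\delta'(Q),\qquad
\delta'(Q)=\frac1A\,\partial_s\delta(Q)=-\frac1B\,\partial_\tau\delta(Q).
\]
With $K=\psi\cdot q\,\chi R_iR_j/\Sigma$ they give
\[
\mathcal I_Y=-\iint\Big[\partial_\tau\Big(\frac{\partial_sK}B\Big)
+\partial_s\Big(\frac{\partial_\tau K}A\Big)
+\delta_{ij}\,\partial_\tau\Big(\frac{\psi\cdot q\,\chi}B\Big)\Big]\delta(Q)\,d\tau\,ds .
\]
In this arrangement $1/A$ is never differentiated in $\tau$, $1/B$ is never
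differentiated in $s$, and nothing is differentiated twice in the same variable.
Thus only the quantities in \eqref{symb} occur. A derivative of $\chi R_iR_j$ costs a
factor $1/r$, and both $r^2/(\Sigma A)$ and $r^2/(\Sigma B)$ are at most $1/(ab)$.
Hence
\begin{equation}\label{product}
|\mathcal I_Y|\lesssim\iint_{s-\tau\ge\eta}
\frac{|\dot\psi|+\lambda_X|\psi|}a\;\frac{|\dot q|+\lambda|q|}b\;\delta(Q)\,d\tau\,ds .
\end{equation}

\smallskip
\noindent\textit{Step 4: integration over the sources.} The measure
$\delta(Q)\,d\tau\,f_0\,dx_0\,dp_0$ equals $f^\flat\,dp\;r\,dr\,d\omega$ on the cone with
vertex $(s,X(s))$. We have $|q|\lesssim m$. Since
$\D c=-\partial_rc^\flat+(v+\omega)\cdot\nabla c$, we also have
\[
|\dot q|\lesssim m+b^{1/2}+|\partial_rc^\flat| .
\]
The function $b^{-1/2}$ is integrable over the directions of $p$, uniformly in
$|v|\le1$. Lemma \ref{calc} therefore gives
\[
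\int\frac{|\dot q|+\lambda|q|}b\,f^\flat dp
\lesssim\frac1r+|\partial_rc^\flat|\log\Big(2+\frac1{|c^\flat|}\Big).
\]
For each $\omega$, the integral of the right side over $\eta\le r\le s$ is
$\lesssim\LL$, by \eqref{oned}. Since $r\lambda_X\lesssim1+m_X/a$, the integral of
\eqref{product} over all sources is bounded by a constant times
\begin{equation}\label{last}
\LL\iint\Big(\frac{|\dot\psi|+|\psi|}a+\frac{m_X|\psi|}{a^2}\Big)d\omega\,ds .
\end{equation}
By Lemma \ref{calc} and $|c_X|\lesssim m_X$, this is
\[
\lesssim\LL\int\Big(|\dot w|+|w|+|w||\dot c_X|\log\Big(2+\frac1{|c_X|}\Big)\Big)ds
\lesssim\int\big(\LL|\dot w|+\LL^2|w|\big)ds .
\]
In the last step we used \eqref{oned} and $\sup|w|\le\int|\dot w|$.

\smallskip
\noindent\textit{Step 5: the potential.} We let $\partial_j$ fall on the source, which
gives the bounded function $G=\zeta\,\partial_jV'(\Phi)$. Define $R$, $Q$ and $A$ as
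before, with a fixed point $y$ in place of $Y(\tau)$. One integration by parts in $s$
gives
\[
\iiint\psi\cdot G\,\chi R_i\,\delta'(Q)\,dy\,d\tau\,ds
=-\iiint G\cdot\partial_s\Big(\frac{\psi\chi R_i}A\Big)\delta(Q)\,dy\,d\tau\,ds .
\]
The coefficient of $\delta(Q)$ is $\lesssim(|\dot\psi|+\lambda_X|\psi|)/a$. So this term
is also bounded by a constant times \eqref{last}.
\end{proof}

\begin{Proposition}\label{lip}
If $h\ge\delta_0$ on $[0,T)$, then $M+\|\partial^2\Phi\|_\infty\lesssim1$ on $[0,T)$.
\end{Proposition}
\begin{proof}
Let $t_0\le t\le t_1$ and $\LL$ be as in Lemma \ref{pair}. A variation $(\xi,\pi)$ of
position and momentum along a characteristic in the support of $f$ satisfies
\[
\dot\xi=O(|\xi|+|\pi|),\qquad
\dot\pi_i=-\sum_j\frac{\xi_j}H\,c_X\cdot\partial_i\partial_j\Phi+O(|\xi|+|\pi|).
\]
We apply Lemma \ref{pair} with $w=\xi_j/H$, for which $|\dot w|\lesssim|\xi|+|\pi|$. The
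quantity $Z=\LL|\xi|+|\pi|$ then obeys
\[
Z(t)\le C_1Z(t_0)+C_1\LL\int_{t_0}^tZ\,ds ,
\]
with $C_1$ independent of $t_0$ and $t_1$. Hence the differential of the flow from
$t_0$ to $t$ has norm $\lesssim\LL\,M(t_1)^{C_1(t_1-t_0)}$. It is symplectic, so its
inverse has the same norm. Since $f$ is constant along the flow,
\[
M(t_1)\lesssim M(t_0)\,M(t_1)^{C_1(t_1-t_0)}\log M(t_1).
\]
If $t_1-t_0\le1/(2C_1)$, this implies $M(t_1)\lesssim M(t_0)^4$. A bounded number of such
steps covers $[0,T)$. Lemma \ref{second} then bounds $\partial^2\Phi$.
\end{proof}

\subsection{Conclusion}\label{end}
For $\varepsilon>0$ we have $H\ge\sqrt\varepsilon$. By Lemma \ref{local} and
Propositions \ref{bounds} and \ref{lip}, the $\varepsilon$-system therefore has a global
smooth solution $(f^\varepsilon,\Phi^\varepsilon)$ for all admissible data. The bounds of
Proposition \ref{bounds} are uniform in $\varepsilon$. In particular the corresponding
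functions $h^\varepsilon$ are uniformly Lipschitz on bounded intervals.

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{local} gives a unique maximal smooth solution $(f,\Phi)$ for
$\varepsilon=0$. Fix $t<T^*$ and let $\delta_0>0$ be a lower bound for $h$ on $[0,t]$.
Consider the largest interval $[0,t_\varepsilon]\subset[0,t]$ on which
$h^\varepsilon\ge\delta_0/2$. On it, Proposition \ref{lip} and Lemma \ref{local} show that
$\Phi^\varepsilon-\Phi=o(1)$ in $C^2$. The characteristics of the two solutions are then
uniformly close, so $h^\varepsilon-h=o(1)$. Consequently $t_\varepsilon=t$ for small
$\varepsilon$. Thus $(f^\varepsilon,\Phi^\varepsilon)\to(f,\Phi)$ with all derivatives, and
$h^\varepsilon\to h$, on compact subintervals of $[0,T^*)$.

Suppose that $T^*<\infty$, and let $C$ be a Lipschitz constant for all $h^\varepsilon$ on
$[0,T^*]$. Assume that $h(t)>C(T^*-t)$ for some $t$. Then, for small $\varepsilon$, the
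functions $h^\varepsilon$ have a common positive lower bound on $[0,T^*]$. The bounds of
Propositions \ref{bounds} and \ref{lip} pass to $(f,\Phi)$ on $[0,T^*)$, and Lemma
\ref{local}(ii) contradicts the maximality of $T^*$. Hence $h(t)\le C(T^*-t)$.

Finally, if $U>0$ and $T^*<\infty$, the bound on $\Phi$ gives a positive lower bound for
$h$ on $[0,T^*)$. This contradicts the last inequality, so $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
By Proposition \ref{bounds}, along a subsequence $\Phi^\varepsilon\to\Phi$ locally
uniformly and $f^\varepsilon\to f$ weakly-$*$ in $L^\infty$. The limit inherits the stated
bounds. By Lemma \ref{split}, the sources $S^\varepsilon$ are relatively compact in
$L^2_{\rm loc}$. After a further extraction, the energy inequality for the wave equation
gives $\partial\Phi^\varepsilon\to\partial\Phi$ in $L^2_{\rm loc}$.

For $p\ne0$ we have $1/H^\varepsilon\to1/H$, and $1/H^\varepsilon\le1/|p|$. Hence
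$1/H^\varepsilon$, $\nabla_pH^\varepsilon$ and $\nabla_xH^\varepsilon$ converge in
$L^1_{\rm loc}$. We can therefore pass to the limit in the weak forms, with initial
data, of \eqref{wave}, of \eqref{energy} and of
\[
\partial_tf+\nabla_x\cdot(f\nabla_pH)-\nabla_p\cdot(f\nabla_xH)=0 .
\]
If $h(0)>0$, the previous proof shows that the limit is the smooth solution on
$[0,T^*)$.
\end{proof}

\end{document}
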